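\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Bip}{Bip}
\newcommand{\XX}{\mathfrak X}
\newcommand{\YY}{\mathfrak Y}

\begin{document}
\title{Graph Isomorphism in Time $n^{O(\log n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides isomorphism of $n$-vertex graphs in time $n^{O(\log n)}=\exp(O(\log^2 n))$. Babai's algorithm takes time $\exp(O(\log^3 n))$. Our bound also holds for String Isomorphism and Coset Intersection. The algorithm is group-theoretic and makes no use of Weisfeiler--Lehman refinement. It has two new ingredients. The first is a bound on how often a chain of permutation groups can lose an alternating quotient, which lets us use local certificates of constant size. The second replaces Babai's Split-or-Johnson routine by recursion on an unbalanced bipartite graph.
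\end{abstract}

\section{Introduction}

How quickly can one decide whether two $n$-vertex graphs are isomorphic? O'Donnell, Wright, Wu and Zhou~\cite{OWWZ14} approached this question through lower bounds. Extending the construction of Cai, F\"urer and Immerman~\cite{CFI92}, they proved that sum-of-squares refutations of isomorphism need degree $\Omega(n)$, even for graphs that are far from isomorphic. They also proved that the problem with a little noise is hard under Feige's random 3XOR hypothesis. These results point to the noiseless problem, attacked by algebraic methods, as the place to look for a fast algorithm.

Babai~\cite{Bab16} then gave a quasipolynomial algorithm, and Helfgott~\cite{Hel17} showed that it runs in time $\exp(O(\log^3 n))$. To our knowledge the exponent $3$ has not been lowered since for general graphs. We lower it to $2$.

\subsection{Graphs and strings}

We work with the following problem of Luks~\cite{Luk82}.

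\begin{definition}
In \textsc{StringIsomorphism} we are given generators of a group $H\le\Sym(\Omega)$ and two functions $x,y$ on $\Omega$, called \emph{strings}. We must find all $g\in H$ with $y(g\omega)=x(\omega)$ for every $\omega\in\Omega$. The answer is empty or a coset, and a coset is described by a representative and generators.
\end{definition}

\begin{theorem}\label{thm:main}
\textsc{StringIsomorphism} on $n$ points can be solved deterministically in time $n^{O(\log n)}$.
\end{theorem}

A graph is a string on the pairs of its vertices. Together with the standard reductions in~\cite{Luk93}, this gives:

\begin{corollary}
The set of isomorphisms between two $n$-vertex graphs can be computed in time $n^{O(\log n)}$. So can coset intersections, set stabilizers and centralizers in permutation groups of degree~$n$.
\end{corollary}

The bound $n^{O(\log n)}$ has long been known for special classes, such as Steiner triple systems~\cite{Mil78}, Hadamard matrices~\cite{Leo79} and tournaments~\cite{BL83}. Grohe, Neuen and Schweitzer~\cite{GNS23} obtained $n^{\mathrm{polylog}\,d}$ for graphs of maximum degree $d$. For groups given by multiplication tables, Qiao and Zhang have recently obtained polynomial time (see~\cite{ZWZ26}).

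The bound is also familiar from the dense version of the gap problem of~\cite{OWWZ14}, in which the graphs are promised to be isomorphic or at edit distance $\epsilon n^2$. That problem can be solved in time $n^{O(\epsilon^{-2}\log n)}$ by Arora, Frieze and Kaplan~\cite{AFK02}, and in time $n^{O(\epsilon^{-1}\log n)}$ by Dahan, Grohe, Neuen and Novotn\'y~\cite{DGNN26}. Theorem~\ref{thm:main} removes both the promise and the dependence on $\epsilon$.

\subsection{Techniques}

We follow Luks's recursion. Its hard case is a group that maps onto a large alternating or symmetric group $\Alt(\mu)$ or $\Sym(\mu)$. Babai's algorithm spends $n^{O(\log n)}$ on each round of this case, in two places. We bring the branching in both down to $n^{O(1)}$.

\paragraph{Local certificates.} Babai examines test sets $T\subseteq[\mu]$ of size $\Theta(\log n)$. For sets of that size, his Unaffected Stabilizer Theorem turns local symmetries of $T$ into automorphisms of the whole string. We use a variant of his procedure with $|T|=14$. A local symmetry may now fail to extend. When it fails, $\Alt(T)$ or $\Sym(T)$ is a quotient of the group acting on the unexamined part of the string, and we pass to the kernel. Theorem~\ref{thm:chains} shows that this can happen only $O(\log n)$ times along a branch of the recursion. The same theorem accounts for the progress made in the other cases.

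\paragraph{Split-or-Johnson.} When there are few local symmetries, one obtains an asymmetric coloring of tuples from $[\mu]$. Babai reduces the group from here with his Design Lemma and Split-or-Johnson routine. We instead extract a bipartite graph with sides of sizes at most $0.01\mu$ and $\mu$, and compute its isomorphisms recursively.

The danger is circularity, since this bipartite graph may be larger than the string that produced it. We show that this matters in only one situation: the string consists of many very short rows, which the group permutes freely. We treat that situation separately, as an isomorphism problem for a set of cosets. Problems of this type were studied by Miller~\cite{Mil83} and Wiebking~\cite{Wie20}.

Like Babai's, our analysis uses consequences of the classification of finite simple groups. They are listed in Section~\ref{sec:prelim}.

\subsection{Organization of the paper}

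Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:chains} proves the bound on subgroup chains, and Section~\ref{sec:coloring} treats asymmetric colorings. Section~\ref{sec:recursion} gives the recursion, using bipartite graph isomorphism as a subroutine. Section~\ref{sec:bip} implements that subroutine, apart from the case of short rows, which is in Section~\ref{sec:rows}. Section~\ref{sec:conclusions} lists open problems.

\paragraph{Proof of the main theorem.} Theorem~\ref{thm:main} follows by combining Proposition~\ref{prop:recursion} with Theorem~\ref{thm:bip}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $v_\ell(a)$ is the exponent of the prime $\ell$ in $a$. Groups act on the left. We write $H_B$ and $H_{(B)}$ for the setwise and pointwise stabilizers of $B$, and $H^B$ for the group induced on an invariant set $B$. We freely use the standard polynomial-time algorithms for permutation groups~\cite{Ser03}.

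A \emph{giant} of degree $m$ is $\Alt(m)$ or $\Sym(m)$ in its natural action. For $m\ge5$, a nontrivial normal subgroup of a giant is a giant, and a subgroup of index less than $m$ contains $\Alt(m)$.

\begin{definition}
A group $P\le\Sym(m)$ is \emph{broken} if no subgroup of $P$ induces a giant on an invariant set of at least $0.99m$ points.
\end{definition}

Subgroups of broken groups are broken.

\subsection{Windows}

An \emph{instance} $(H,\Delta,x,y)$ includes an $H$-invariant \emph{window} $\Delta\subseteq\Omega$. It asks for
\[
\Iso_H^\Delta(x,y)=\{g\in H: y(g\omega)=x(\omega)\text{ for all }\omega\in\Delta\}.
\]
This set is empty or a left coset of $\Aut_H^\Delta(x)=\Iso_H^\Delta(x,x)$. To search a coset $gH$, we replace $y$ by $y\circ g$. We use two operations from~\cite{Luk82}.
\begin{itemize}
\item To \emph{branch to} a subgroup $K\le H$, we search each left coset of $K$ and combine the answers.
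\item In the \emph{chain rule}, we solve the instance on one orbit, restrict to the resulting coset, and continue with the rest of the window. This produces transitive instances whose windows partition $\Delta$. Each of these windows lies in an orbit of $H$, and each group has the form $\Aut_H^{\Delta'}(x)$.
\end{itemize}

Let $\Str(n)$ be the time our algorithm takes on at most $n$ points. A \emph{bipartite call} is an instance with group $\Sym(A_1)\times\Sym(A_2)$ and domain $A_1\times A_2$. Let $\Bip(m)$ be the time we need for such a call when $|A_1|,|A_2|\le m$.

\subsection{Primitive groups}

A \emph{Cameron group} with parameters $(m,k,r)$, where $1\le k\le m/2$, is a primitive group $P$ with $\Alt(m)^r\le P\le\Sym(m)\wr\Sym(r)$, acting on $r$-tuples of $k$-subsets of $[m]$. For large $m$ this structure can be found in polynomial time~\cite{BLS87}.

\begin{fact}[\cite{Cam81,Mar02}]\label{fact:cameron}
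A primitive group of degree $b$ is a Cameron group or has order $O(b^{1+\log b})$.
\end{fact}

\begin{fact}[O'Nan--Scott; see~\cite{DM96}]\label{fact:ons}
A primitive group $P$ of degree $n$ is of one of the following kinds:
\begin{enumerate}[(i)]
\item a subgroup of $\mathrm{AGL}_e(p)$, with $n=p^e$;
\item almost simple;
\item of diagonal type, with $n=|S|^{r-1}$ and $|P|$ dividing $|S|^r\,|\Out S|\,r!$, where $S$ is nonabelian simple and $r\ge2$;
\item a subgroup of $\Sym(d)\wr\Sym(r)$ acting on $[d]^r$, with $d,r\ge2$.
\end{enumerate}
\end{fact}

\begin{fact}[see~\cite{Cam81,DM96}]\label{fact:cfsg}
Every $6$-transitive group is a giant. If $S$ is a nonabelian simple group, then $\Out S$ is solvable and $|\Out S|\le|S|$.
\end{fact}

\section{Chains of subgroups}\label{sec:chains}

\begin{definition}
Let $K'\le K$ act on a set containing $\omega$, and let $m\ge14$. The pair $(K,K')$ is a \emph{cut of degree $m$ at $\omega$} if there is a homomorphism $\psi\colon K\to\Sym(m)$ such that $\psi(K)$ is a giant, $\psi$ factors through $K^{K\omega}$, and $\psi(K')$ is broken. It is a \emph{kill} if, in addition, $m=14$ and $\psi(K')=1$.

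Consider all chains $H\ge H_0\ge H_1\ge\dots\ge H_l$. Let $\kappa(H,\omega)$ be the largest possible number of steps $(H_i,H_{i+1})$ that are kills at $\omega$. Let $\lambda(H,\omega)$ be the largest possible sum of $\log m$ over the steps that are cuts at $\omega$, counting one degree $m$ per step.
\end{definition}

Both numbers depend only on the permutation group induced on $H\omega$. Neither increases when we pass to a subgroup. Passing through a kill lowers $\kappa$ by at least $1$, and passing through a cut of degree $m$ lowers $\lambda$ by at least $\log m$.

\begin{theorem}\label{thm:chains}
If $|H\omega|=n$, then $\kappa(H,\omega)=O(\log n)$ and $\lambda(H,\omega)=O(\log^2n)$.
\end{theorem}

The proof transfers cuts to smaller actions. The argument with subdirect products in the next lemma is similar to one in Babai's proof of the Unaffected Stabilizer Theorem~\cite{Bab16}.

\begin{lemma}\label{lem:transfer}
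Let $K\le H$, and let $(K,K')$ be a cut at $\omega$, witnessed by $\psi$.
\begin{enumerate}[(a)]
\item Suppose $H$ also acts on a set containing $p_1,\dots,p_j$, and $H_{p_1}\cap\dots\cap H_{p_j}\le H_\omega$. Then $\psi$ witnesses a cut at some $p_s$.
\item Suppose $B\ni\omega$ is a block of $H$ in $H\omega$. Then either $\psi$ witnesses a cut at $B$, for the action on blocks, or its restriction witnesses that $(K_B,K'_B)$ is a cut at $\omega$.
\end{enumerate}
In both parts the degree is preserved and kills go to kills. Hence
\[
\kappa(H,\omega)\le\sum_s\kappa(H,p_s),\qquad \kappa(H,\omega)\le\kappa(H,B)+\kappa(H_B,\omega),
\]
and the same inequalities hold for $\lambda$.
\end{lemma}

\begin{proof}
We first note the following. Suppose $\psi(L)$ is a giant and $L_1,\dots,L_j$ are normal in $L$, with $\psi(\bigcap L_s)=1$. Then $\psi(L_s)=1$ for some $s$. Indeed, otherwise every $\psi(L_s)$ contains $\Alt(m)$. Then so does the image of the iterated commutator of the $L_s$, which lies in $\bigcap L_s$.

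(a) Let $L_s$ be the kernel of $K$ on $Kp_s$. The intersection of the $L_s$ is normal in $K$ and fixes $\omega$, so it fixes $K\omega$ pointwise. Thus $\psi$ is trivial on it, and therefore on some $L_s$.

(b) Let $L$ be the kernel of $K$ on its orbit of blocks through $B$. If $\psi(L)=1$, we have the first alternative. Otherwise $\psi(L)$ is a giant. Put $B'=B\cap K\omega$, which is the $K_B$-orbit of $\omega$. The $K$-conjugates of $L_{(B')}$ are normal in $L$, and their intersection fixes $K\omega$ pointwise. So $\psi$ is trivial on one of them, and hence on $L_{(B')}$.

Both $K_{(B')}$ and $L$ are normal in $K_B$, so $[K_{(B')},L]\le L_{(B')}$. Therefore $\psi(K_{(B')})$ centralizes a giant and is trivial. So $\psi$ restricted to $K_B$ factors through the action on $B'$. Its image contains the giant $\psi(L)$, and $\psi(K'_B)\le\psi(K')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chains}]
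We may assume that $H$ is faithful on $H\omega$. We use induction on $n$, and then on $|H|$. Both numbers vanish when $n=1$, so let $n\ge2$. We may assume that a chain starts with a proper inclusion $H>H_1$. Below, $C$ is a large absolute constant.

\medskip\noindent\emph{The bound on $\kappa$.} We prove $\kappa\le C\log n-1$. If $H$ is imprimitive, this follows from Lemma~\ref{lem:transfer}(b) and induction. So let $H$ be primitive, and apply Fact~\ref{fact:ons}. The index of a kill is divisible by $15$, so $\kappa\le\min\{v_3(|H|),v_5(|H|)\}$.

In the affine case, choose $\ell\in\{3,5\}\setminus\{p\}$. Since $v_\ell(p^i-1)\le4\log p+v_\ell(i)$, we have $v_\ell(|H|)\le4e\log p+e\le5\log n$. In the diagonal case, $v_3(|H|)\le(r+1)\log|S|+r/2\le4\log n$.

Let $H$ be almost simple. If the first step is a kill, then the socle of $H$ is $\Alt(14)$ by Fact~\ref{fact:cfsg}, so $|H|$ is bounded. Otherwise we apply induction to $H_1$.

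Finally let $H\le\Sym(d)\wr\Sym(r)$. At most $v_3(r!)\le r/2$ kills have a witness that factors through the action on the coordinates $[r]$. Let $H$ act on $[r]\times[d]$, and put $p_i=(i,\omega_i)$. By Lemma~\ref{lem:transfer}(a), every other kill is a kill at some $p_i$. By part (b), it gives a kill at $p_i$ inside the stabilizer of coordinate $i$, where the orbit has at most $d$ points. Hence
\[
\kappa\le r/2+r(C\log d-1)\le C\log n-1.
\]

\medskip\noindent\emph{The bound on $\lambda$.} Put $f(n)=C\log^2n$. We prove that $\lambda\le f(n)$, and that $\lambda\le f(n)-\log n$ unless $H$ is a giant. A cut of degree $m$ has index at least $m$, so $\lambda\le\log|H|$. This settles all $n$ below any fixed constant, and all primitive groups of order $O(n^{1+\log n})$.

If $H$ is imprimitive, with $n_1$ blocks of size $n_2$, then
\[
\lambda\le f(n_1)+f(n_2)=f(n)-2C\log n_1\log n_2\le f(n)-C\log n.
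\]

Let $H$ be a Cameron group with $kr\ge2$. It acts on $[r]\times[m]$, and $\omega$ is determined by $kr$ points of that set. Both parts of Lemma~\ref{lem:transfer} together give $\lambda\le kr\,(f(m)+f(r))$. We claim that, for large $n$,
\[
kr(\log^2m+\log^2r)\le0.9\,r^2\log^2\tbinom mk=0.9\log^2n.
\]
If $m$ is bounded, then $r$ is large and this is clear. Let $m$ be large. For $k\ge2$ we have $k\log^2m\le0.9\log^2\binom mk$, because $\binom mk\ge(m/k)^k$ and $\sqrt k\log(m/k)\ge1.1\log m$ for $2\le k\le m/2$. This handles $r=1$. For $r\ge2$, use $k\log^2m\le\log^2\binom mk$ and $\log^2r\le2r$; the two terms are then at most $0.5\log^2n$ and $0.4\log^2n$. Thus $\lambda\le0.9f(n)\le f(n)-\log n$.

By Fact~\ref{fact:cameron}, the only remaining case is that $H$ is a giant. If the first step is not a cut, we apply induction to $H_1$. If it is a cut, then its degree is $n$ and $H_1$ is broken. Either $|H_1\omega|<0.99n$, or $H_1$ does not induce a giant on $H_1\omega$. In both cases induction gives $\lambda(H_1,\omega)\le f(n)-\log n$, and so $\lambda\le f(n)$.
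\end{proof}

\section{Asymmetric colorings}\label{sec:coloring}

Consider a coloring of the $j$-tuples of distinct points of a set. Two points are \emph{twins} if their transposition preserves the coloring. This is an equivalence relation. The next lemma takes the place of the Design Lemma and the Split-or-Johnson routine of~\cite{Bab16}.

\begin{lemma}\label{lem:coloring}
Let $m$ be large, and let $\XX,\YY$ be colorings of the $14$-tuples of distinct points of $[m]$. Suppose that $\XX$ has no twin class of more than $0.9m$ points. Then we can find a broken group $P\le\Sym(m)$, and $m^{O(1)}$ left cosets of $P$ that contain every isomorphism from $\XX$ to $\YY$. This takes time $m^{O(1)}$ and $m^{O(1)}$ bipartite calls. In each call the sides $Z,Y$ partition $[m]$, and $|Z|\le0.01m$.
\end{lemma}

\begin{proof}
We choose at most $14$ points and build from them and $\XX$ a structure on $[m]$ whose automorphism group $P$ is broken. For every choice of images of those points, we run the same construction on $\YY$. The permutations matching the two structures form a coset of $P$ or the empty set, and every isomorphism lies in one of these cosets.

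We use induction on the arity $j$, for colorings on a subset $X\subseteq[m]$ with no twin class larger than $0.9m$. Points removed from $X$ get a special color. If $j=1$, the coloring itself is the required structure.

Let $j\ge2$. The \emph{link} of $v\in X$ colors each $(j-1)$-tuple in $X\setminus\{v\}$ by the list of colors obtained by inserting $v$ in each position. If some link has no twin class larger than $0.9m$, we choose that point $v$ and apply induction.

Otherwise each link has a unique twin class $M_v$ larger than $0.9m$. Form a digraph with an arc from $v$ to every point of $X\setminus(M_v\cup\{v\})$. Its out-degrees are at most $0.1m$. Let $U$ be the set of vertices of in-degree zero.

If $a,b\in U$, then $a,b\in M_v$ for all other $v$. So their transposition preserves the color of every tuple containing a third point. For $j\ge3$ this means that $a$ and $b$ are twins. For $j=2$, let $c(v)$ be the color of $M_v$ in the link of $v$. Then $a$ and $b$ are twins provided that $c(a)=c(b)$.

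Now color each $v\in X$ by the following data: whether $v\in U$, the number of points reachable from $v$, the size of its strong component, and $c(v)$ if $j=2$. If every color class has fewer than $0.99m$ points, this coloring is the required structure. Otherwise let $Q$ be the class with at least $0.99m$ points. It is disjoint from $U$, since otherwise it would consist of twins. There are three cases.

\begin{enumerate}
\item \emph{More than $0.01m$ points are reachable from some $v$.} Choose $v$, and let $Z$ be the largest ball around $v$, in directed distance, with at most $0.01m$ points. The next ball is larger than $0.01m$. So fewer than $0.99m$ points outside $Z$ receive no arc from $Z$.

\item \emph{Case 1 fails, and the strong components in $Q$ are not singletons.} They partition $Q$ into parts with between $2$ and $0.01m$ points. Take $Q$ with this partition as the structure. An orbit of size at least $0.99m$ of a subgroup of $P$ lies in $Q$ and inherits a nontrivial invariant partition. So $P$ is broken.

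\item \emph{Case 1 fails, and the strong components in $Q$ are singletons.} An arc inside $Q$ would join two points from which equally many points are reachable, and these would lie in one strong component. So there is no such arc. Put $Z=[m]\setminus Q$. Every point outside $Z$ receives an arc from $Z$.
\end{enumerate}

In cases 1 and 3, the structure is the bipartite graph of arcs from $Z$ to $Y=[m]\setminus Z$, with its sides distinguished. Bipartite calls compute $P$ and the cosets. Fewer than $0.99m$ points of $Y$ share any one neighborhood in $Z$. For the empty neighborhood we have just seen this, and for the others it follows from the bound on out-degrees.

Suppose a subgroup of $P$ induces a giant on a set $M$ with $|M|\ge0.99m$. Then $M\subseteq Y$. Since $|Z|!<|M|!/2$, the kernel of this subgroup on $Z$ acts nontrivially on $M$, and hence transitively. So all points of $M$ have the same neighborhood, which is a contradiction.
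\end{proof}

\section{The recursion}\label{sec:recursion}

Throughout this section, $n$ is a fixed, sufficiently large upper bound on the size of the domain.

\begin{proposition}\label{prop:recursion}
$\Str(n)\le n^{O(\log n)}\cdot\Bip(n)$.
\end{proposition}

By the chain rule it suffices to treat a transitive instance $(H,\Delta,x,y)$. Put $d=|\Delta|$. The case $d=1$ is trivial, so let $d\ge2$.

A \emph{top} is the primitive group induced by $H$ on a system of maximal blocks of $\Delta$. Every block is the smallest block containing some set of at most $1+\log d$ points. So all tops can be listed in time $n^{O(\log n)}$.

A top is \emph{large} if it is a Cameron group with parameters $(\mu,k,r)$ and $\mu>3\log n$. We call $\mu$ its \emph{parameter}. In this case $k\le\mu/3$ and $r\le\log n$, because $\binom\mu k^r\le n$. Every other top is \emph{cheap}. By Fact~\ref{fact:cameron}, a cheap top of degree $b$ has order $n^{O(\log b)}$.

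\subsection{The algorithm}

If there is a cheap top, we branch to its kernel and apply the chain rule.

Otherwise we choose a large top with the \emph{smallest} parameter $\mu$. We branch to the stabilizer $G$ of one of its $r$ coordinates. This gives a homomorphism $\varphi\colon G\to\Sym(\mu)$ with giant image. It also gives an equivariant map $\sigma$ from $\Delta$ onto the $k$-subsets of $[\mu]$, whose fibers all have the same size. We let $G$ act on $[\mu]$ through $\varphi$. From now on, ``isomorphism'' means an element of $G$ that matches the strings on $\Delta$.

\paragraph{Step 1: local isomorphisms.} For strings $u,v\in\{x,y\}$ and $14$-element sets $T,T'\subseteq[\mu]$, let
\[
C_0(u,T;v,T')=\{g\in G:gT=T'\}.
\]
Given the sets $C_j$, let $W_j(u,T)$ be the union of those orbits of the group $C_j(u,T;u,T)$ in $\Delta$ that have at most $d/2$ points. Put
\[
C_{j+1}(u,T;v,T')=\{g\in C_j(u,T;v,T'): v(g\omega)=u(\omega)\text{ for all }\omega\in W_j(u,T)\}.
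\]
By induction on $j$, these sets are closed under inverses and under products with matching ends. Indeed, if this holds for $j$, then each $g\in C_j(u,T;v,T')$ conjugates $C_j(u,T;u,T)$ to $C_j(v,T';v,T')$. It therefore carries $W_j(u,T)$ to $W_j(v,T')$, and the claim for $j+1$ follows.

In particular each $C_j$ is empty or a coset. The chain rule computes $C_{j+1}$ using windows of size at most $d/2$. The sets $W_j$ grow with $j$, so the process stabilizes after $O(d)$ rounds. Write $C$ and $W$ for the limits, and put
\[
L_T=C(x,T;x,T),\qquad \Delta_T=\Delta\setminus W(x,T),\qquad A_T=(L_T)_{(\Delta_T)}.
\]
The construction gives three properties:
\begin{itemize}
\item every isomorphism from $x$ to $y$ that maps $T$ to $T'$ lies in $C(x,T;y,T')$;
\item $\Delta_T$ is empty or a single orbit of $L_T$;
\item $A_T\le\Aut_G^\Delta(x)$, because $A_T$ preserves $x$ on $W(x,T)$ and fixes the other points of $\Delta$.
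\end{itemize}

\paragraph{Step 2: a symmetry that does not extend.} Suppose that for some $T$ the group $L_T$ induces a giant on $T$, but $A_T$ does not. Then $\Delta_T\neq\emptyset$. Since $A_T$ is normal in $L_T$, it acts trivially on $T$. Hence $(L_T,(L_T)_{(T)})$ is a kill at every point of $\Delta_T$.

For each $T'$, split $C(x,T;y,T')$ into at most $14!$ cosets of $(L_T)_{(T)}$. Solve each on the window $\Delta_T$ by the chain rule. The union of the answers is the set of all isomorphisms, and we are done.

\paragraph{Step 3: a coloring.} Otherwise, color the $14$-tuples of distinct points of $[\mu]$, once for $x$ and once for $y$. Two tuples get the same color if an element of the corresponding set $C(u,T;v,T')$ maps one to the other. By Step 1 this is an equivalence relation. Call the two colorings $\XX$ and $\YY$. Every isomorphism from $x$ to $y$ induces an isomorphism from $\XX$ to $\YY$.

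\paragraph{Step 4: the symmetric case.} Suppose $\XX$ has a twin class $M$ with $|M|>0.9\mu$. For each $14$-element set $T\subseteq M$, all orderings of $T$ have the same color. So $L_T$ induces $\Sym(T)$. Since Step 2 did not apply, $A_T$ induces a giant on $T$.

Let $F$ be generated by these groups $A_T$. It consists of automorphisms of $x$, so it preserves $M$. Any two $6$-tuples in $M$ lie in a common $T$, so $F$ is $6$-transitive on $M$. By Fact~\ref{fact:cfsg}, it induces a giant on $M$.

If $\YY$ has no twin class $M'$ of size $|M|$, there is no isomorphism. Otherwise every isomorphism lies in the coset $\{g\in G:gM=M'\}$ of $G_M$. The subgroup $G_{(M)}F$ has index at most $2$ in $G_M$. So it suffices to search at most two cosets of $G_{(M)}$, and to multiply the answers on the right by $F$.

The set $\sigma(\omega)\cap M$ is constant on each orbit of $G_{(M)}$. If it is nonempty, the orbit has at most $dk/\mu\le d/3$ points. If it is empty, the orbit has at most $0.1d$ points. We finish by the chain rule.

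\paragraph{Step 5: the asymmetric case.} Otherwise we apply Lemma~\ref{lem:coloring}. It gives $\mu^{O(1)}$ cosets of $\varphi^{-1}(P)$ that contain every isomorphism, with $P$ broken. We search each by the chain rule.

For every $\omega\in\Delta$, the pair $(G,\varphi^{-1}(P))$ is a cut of degree $\mu$ at $\omega$. Indeed, $\sigma$ maps $G\omega$ onto all the $k$-subsets, so $\varphi$ factors through $G^{G\omega}$.

\subsection{Running time}

For a transitive instance and any $\omega\in\Delta$, define
\[
\Phi(H,\Delta)=\bigl(\log|\Delta|+\kappa(H,\omega)\bigr)\log n+\lambda(H,\omega).
\]
This does not depend on $\omega$, and it is $O(\log^2n)$ by Theorem~\ref{thm:chains}. None of its three terms increases when we pass to an orbit of a subgroup.

\begin{lemma}\label{lem:tree}
The recursion tree has $n^{O(\log n)}$ nodes. This remains true if some nodes are solved by other means. It also remains true if a node with a large top makes $n^{O(1)}$ additional recursive calls, each with $\Phi$ smaller by at least $\log n$.
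\end{lemma}

\begin{proof}
Let $c$ be a suitable absolute constant. A cheap top of degree $b$ leads to at most $n^{c\log b}$ calls. Their windows have size at most $d/b$, so each lowers $\Phi$ by at least $\log b\log n$.

With a large top, the calls in Steps 1 and 4 halve the window, and those in Step 2 lower $\kappa$. In Step 5, each coset produces at most one call that does not halve the window, and that call lowers $\lambda$ by at least $\log\mu$. So there are at most $n^c$ calls that lower $\Phi$ by $\log n$, and at most $\mu^c$ other calls, which lower it by $\log\mu$.

By induction, the tree below a node has at most $2^{(c+2)\Phi}$ nodes.
\end{proof}

Apart from its recursive calls, a node takes time $n^{O(\log n)}$ and makes $n^{O(1)}$ bipartite calls. The sides in these calls have size at most $\mu\le n$. This proves Proposition~\ref{prop:recursion}.

\section{The bipartite problem}\label{sec:bip}

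\begin{theorem}\label{thm:bip}
$\Bip(m)\le m^{O(\log m)}$.
\end{theorem}

We use the following lemma, which is proved in Section~\ref{sec:rows}.

\begin{lemma}[Short rows]\label{lem:rows}
Let $m$ be large. Suppose $H$ preserves a partition of $\Delta$ into between $m^{0.99}$ and $m$ \emph{rows}, each of size $s\le m^{0.02}$, and induces a giant on the set of rows. If the domain has at most $m^2$ points, then $(H,\Delta,x,y)$ can be solved in time $m^{O(\log m)}\cdot\Bip(m^{0.05})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
For bounded $m$ we use brute force. Otherwise we run the recursion of Section~\ref{sec:recursion} with $n=m^2$. Every node will have a group $H\le\Sym(A_1)\times\Sym(A_2)$ and a window $\Delta\subseteq A_1\times A_2$, with $|A_1|,|A_2|\le m$.

Nodes with a cheap top make no bipartite calls. At a node whose chosen parameter is $\mu\le m^{0.99}$, each bipartite call costs at most $\Bip(m^{0.99})$. It remains to treat a node at which all tops are large, with parameter at least $\mu>m^{0.99}$.

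Let $\Delta_i$ be the projection of $\Delta$ to $A_i$. If $|\Delta_i|>1$, choose a top of $\Delta_i$. It is also a top of $\Delta$, and its degree is at most $m<\binom\mu2$. So it is a giant of some degree $\mu_i\ge\mu$, and its blocks in $\Delta_i$ have size at most $m^{0.01}$. If one projection is a single point, Lemma~\ref{lem:rows} applies, with the blocks of the other projection as rows.

Otherwise let $\bar\Delta$ be the image of $\Delta$ in $[\mu_1]\times[\mu_2]$. The group induced by $H$ on $[\mu_1]\sqcup[\mu_2]$ is a subdirect product of two giants. By Goursat's lemma there are two possibilities. Either it contains $\Alt(\mu_1)\times\Alt(\mu_2)$, or the two sets can be identified so that $H$ acts on both in the same way. This leaves three cases:
\begin{enumerate}
\item the sets are identified, and $\bar\Delta$ is the diagonal;
\item the sets are identified, and $\bar\Delta$ is the set of ordered pairs of distinct points;
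\item the group contains $\Alt(\mu_1)\times\Alt(\mu_2)$, and $\bar\Delta=[\mu_1]\times[\mu_2]$.
\end{enumerate}
In case 1, the fibers of $\Delta\to\bar\Delta$ have size at most $m^{0.02}$. We solve the node by Lemma~\ref{lem:rows}.

In cases 2 and 3, we run the node normally and answer its bipartite calls \emph{inside the same recursion}. For a call with sides $Z,Y$, we branch to $\Alt(Z)\times\Alt(Y)$ and apply the chain rule. Recall that $|Z|+|Y|=\mu$.

In both cases, the action of $\Alt(Z)\times\Alt(Y)$ on $Z\times Y$ is induced by a subgroup of $H$ on a subset of $\bar\Delta$. By Lemma~\ref{lem:transfer}(a) with $j=1$, the values of $\kappa$ and $\lambda$ at a point of $\bar\Delta$ are at most their values at a point of $\Delta$. So $\kappa$ and $\lambda$ do not increase in the new calls. Moreover,
\[
|Z||Y|\le0.01\mu^2\le\tfrac12\mu(\mu-1)\le\tfrac12|\Delta|.
\]
Hence each new call lowers $\Phi$ by at least $\log n$, and Lemma~\ref{lem:tree} still applies.

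We obtain $\Bip(m)\le2^{C\log^2m}\cdot\Bip(m^{0.99})$ for an absolute constant $C$. The exponents form a geometric series, so $\log\Bip(m)=O(\log^2m)$.
\end{proof}

\section{Short rows}\label{sec:rows}

In this section we prove Lemma~\ref{lem:rows}. We first describe the group. We then rewrite the instance so that it has a second, small coordinate. Finally we show that, after this rewriting, the recursion makes bipartite calls only with small sides.

\subsection{The group}

Splitting statements like part (i) below go back to Babai, Luks and Seress~\cite{BLS97}. We include a proof.

\begin{claim}\label{claim:structure}
Let a permutation group $H$ preserve a partition of its domain into a set $E$ of at least $10s$ rows of size $s$, and induce $\Alt(E)$ on them. In polynomial time we can identify each row with $[s]$ and find groups $N\trianglelefteq D\le\Sym(s)$ such that:
\begin{enumerate}[(i)]
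\item $H$ contains the \emph{standard} copy of $\Alt(E)$, consisting of the maps $(i,a)\mapsto(\pi i,a)$;
\item every element of $H$ has the form $(i,a)\mapsto(\pi i,w_ia)$, with all $w_i$ in one coset of $N$ in $D$, and every coset occurs;
\item for any row $j$, every choice of $w_i\in N$ for $i\ne j$ is realized by an element with $\pi=1$.
\end{enumerate}
Here $N$ is the group induced on a row by the elements that fix all rows setwise and move points only in that row and one other given row.
\end{claim}

\begin{proof}
Let $K$ be the kernel of $H$ on $E$. Choose an odd prime $r$ with $s<r\le2s+1$. Then $r$ does not divide $|K|$. So each $r$-cycle on $E$ lifts to an element of order $r$, and this lift fixes all other rows pointwise.

Take two such lifts whose cycles share exactly one row. Their commutator has order $3$, permutes three rows cyclically, and fixes all other points. Call such an element a \emph{clean $3$-cycle}. By conjugation there is one on every triple of rows.

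Clean $3$-cycles on rows $1,2,3$ and on rows $3,4,5$ identify these five rows and generate the standard $\Alt(5)$. To add a row $j$, take a clean $3$-cycle $c$ on $j$ and two old rows $a,b$, with $cb=j$. Take a standard $3$-cycle on $b$ and two further old rows $e,f$, and conjugate it by $c$. The result is a clean $3$-cycle on $j,e,f$ that agrees with the existing identification of $e$ and $f$. Use it to identify row $j$. This proves (i).

Let $D$ be the projection of $K$ to a row, and define $N$ as in the statement. By (i), neither depends on the rows chosen. Clearly $N\trianglelefteq D$. Multiplying elements supported on the pairs of rows $\{i,j\}$ gives (iii).

For (ii), let $(w_i)\in K$. Its commutator with a suitable standard $3$-cycle on rows $1,2,3$ is supported on those rows and has first component $w_1w_2^{-1}$. A second commutator, with a standard $3$-cycle on rows $1,4,5$, is supported on two rows and has the same first component. Hence $w_1w_2^{-1}\in N$. The same holds for any two rows, and $H=K\rtimes\Alt(E)$.
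\end{proof}

\subsection{From rows to cosets}

\begin{definition}
A \emph{coset instance} has domain $[s]\times E\times[s]$, a partition of $E$ into classes $E_c$, and group
\[
D\times\prod_c\bigl(S_c\wr\Sym(E_c)\bigr),\qquad S_c\le D\le\Sym(s).
\]
The factor $D$ acts on the first coordinate, and the wreath products act on the last two. The strings are the indicator functions of $\{(g_ib,i,b):i\in E,\ b\in[s]\}$ and $\{(h_ib,i,b):i\in E,\ b\in[s]\}$, where $g_i,h_i\in D$.
\end{definition}

\begin{claim}\label{claim:cosets}
Suppose $H$ induces a giant on a set $E$ of at least $10s$ rows of size $s$ that partition $\Delta$. Then $(H,\Delta,x,y)$ reduces to at most $2|E|$ coset instances. The reduction takes polynomial time and polynomially many calls to \textsc{StringIsomorphism} on $s$ points. No coset instance is needed if $N$ is transitive and $x,y$ are $0/1$ strings with at most one $1$ in each row.
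\end{claim}

\begin{proof}
Branch to the subgroup that is even on $E$ and fixes one row $j$ setwise. By the chain rule we may leave row $j$ for last, when it is an instance on $s$ points. So delete $j$ from $E$.

By Claim~\ref{claim:structure}, the group induced on the remaining rows consists of \emph{all} maps $(i,a)\mapsto(\pi i,w_ia)$ with $\pi$ even and the $w_i$ in a common coset of $N$ in $D$. We drop the condition that $\pi$ be even, since it can be imposed on the answer afterwards.

View the rows $x_i,y_i$ as strings on $[s]$, and sort them into $D$-orbits with representatives $z_c$. Each orbit must occur equally often in $x$ and $y$, or there is no isomorphism. After reordering the rows of $y$, we have $x_i=g_iz_c$ and $y_i=h_iz_c$ for $i\in E_c$, with $g_i,h_i\in D$. Put $S_c=N\cdot\Aut_D(z_c)$.

Fix $\delta\in D$ and $\pi\in\Sym(E)$. There are $w_i\in\delta N$ with $w_ix_i=y_{\pi i}$ for all $i$ if and only if $\pi$ preserves the classes and
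\begin{equation}\label{eq:coset}
\delta g_i\in h_{\pi i}S_c\qquad\text{for all $c$ and all $i\in E_c$}.
\end{equation}
In the coset instance, the map $(a,i,b)\mapsto(\delta a,\pi i,\rho_ib)$ matches the strings if and only if $\delta g_i=h_{\pi i}\rho_i$ for all $i$. So solving that instance gives the coset of all pairs $(\delta,\pi)$ satisfying~\eqref{eq:coset}.

Calls on $s$ points lift a representative and the generators of this coset to suitable tuples $(w_i)$. They also compute the remaining generators, which are those of $\prod_i\Aut_N(x_i)$.

Under the last hypothesis of the claim, each $\Aut_D(z_c)$ contains a point stabilizer of $D$. Since $N$ is transitive, $S_c=D$. Then~\eqref{eq:coset} holds automatically.
\end{proof}

\subsection{Solving coset instances}

Put $\tau=\lfloor m^{0.05}\rfloor$, so that $\tau\ge10s$. Call a group \emph{thin} if it has no section isomorphic to $\Alt(\tau)$. Thin groups are closed under subgroups, quotients and extensions.

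Let $H\le\Sym(s)\times(\Sym(s)\wr\Sym(E))$. A \emph{clean copy} in $H$ is a subgroup that acts trivially on the first coordinate and acts on $E\times[s]$ as follows. It is the standard alternating group on some $\tau$ rows, under some identification of these rows, and it fixes all other rows pointwise. Let $\Lambda(H)$ be the normal subgroup generated by the clean copies. Call $H$ \emph{tame} if $H/\Lambda(H)$ is thin. The group of a coset instance is tame.

\begin{claim}\label{claim:tame}
Let $H$ be tame.
\begin{enumerate}[(a)]
\item Every subgroup containing the kernel of a homomorphism from $H$ to a thin group is tame.
\item For every string $u$ and every $H$-invariant set $\Delta$, the group $H'=\Aut_H^\Delta(u)$ is tame.
\end{enumerate}
\end{claim}

\begin{proof}
Put $\Lambda=\Lambda(H)$. A clean copy is isomorphic to the simple group $\Alt(\tau)$, so it lies in the kernel of every homomorphism to a thin group. This gives (a).

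For (b), note that $\Lambda$ is the direct product of groups $\Lambda_Q$, one for each nontrivial orbit $Q$ of $\Lambda$ on $E$. The factor $\Lambda_Q$ induces $\Alt(Q)$ on $Q$ and fixes the other rows pointwise. Apply Claim~\ref{claim:structure} to $\Lambda_Q$. This group is generated by clean $3$-cycles, each of which fixes some row of $Q$ pointwise. By part (ii), all components $w_i$ of its elements therefore lie in $N$.

Label row $i\in Q$ by the restriction of $u$ to $[s]\times\{i\}\times[s]$, with blanks outside $\Delta$. Call two rows of $Q$ equivalent if their labels lie in the same orbit of $N$, acting on the last coordinate. Then $H'\cap\Lambda$ preserves each equivalence class.

For a class $R$, choose $w_i\in N$ carrying one fixed label to the label of row $i$, for each $i\in R$. Conjugating the standard $\Alt(R)$ by $(w_i)$ gives a copy of $\Alt(R)$ that preserves $u$ on $\Delta$. Each $3$-cycle of this copy involves only three of the $w_i$, so it lies in $\Lambda_Q$ by parts (i) and (iii). If $|R|\ge\tau$, the copy is generated by clean copies, and so it lies in $\Lambda(H')$.

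It follows that $(H'\cap\Lambda)/\Lambda(H')$ is built by extensions from sections of $\Sym(s)$, of groups of order $2$, and of symmetric groups of degree less than $\tau$. So it is thin. The group $H'/(H'\cap\Lambda)$ embeds in $H/\Lambda$ and is thin too. Hence $H'$ is tame.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rows}]
By Proposition~\ref{prop:recursion}, an instance on at most $s$ points takes time $m^{O(\log m)}\Bip(\tau)$. By Claim~\ref{claim:cosets}, it remains to solve a coset instance within the same bound. Its domain has at most $m^2$ points. We run the recursion of Section~\ref{sec:recursion} with $n=m^2$, and we show that all groups that arise are tame.

A cheap top has order $m^{O(\log m)}<\tau!/2$, so it is thin. A large top with parameter less than $\tau$ is also thin. At a node using such a top, every new group is obtained by repeating two operations. One is to take a subgroup containing the kernel of a homomorphism to a thin group, namely the top or $\Sym(14)$. The other is to take the automorphisms of a string on a window. By Claim~\ref{claim:tame}, the new groups are tame. The bipartite calls at such a node have sides smaller than $\tau$.

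Now consider a node $(H,\Delta)$ with $|\Delta|\ge2$ at which all tops are large, with parameter at least $\tau$. We solve it directly. The group $\Lambda(H)$ is transitive on $\Delta$. Otherwise its orbits would form a block system, some top would be a quotient of $H/\Lambda(H)$, and that top would be thin.

Since $\Lambda(H)$ acts trivially on the first coordinate, $\Delta\subseteq\{a\}\times Q\times[s]$ for a single point $a$ and a single orbit $Q$ of $\Lambda(H)$ on $E$, with $|Q|\ge\tau$. So $H$ induces a giant on the rows of $\Delta$.

The group $N$ of $\Lambda_Q$ is transitive on each of these rows, because $\Lambda_Q$ is transitive on $\Delta$ and all its components lie in $N$. The group $N$ of $H^\Delta$ contains its restriction, by the description at the end of Claim~\ref{claim:structure}, and so it is transitive too.

Finally, both strings have at most one $1$ in each row of $\Delta$, since the first coordinate is fixed. This property is preserved when a string is shifted by a group element. The last statement of Claim~\ref{claim:cosets} therefore solves the node with polynomially many calls on at most $s$ points.

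By Lemma~\ref{lem:tree} there are $m^{O(\log m)}$ nodes, and each costs at most $m^{O(\log m)}\Bip(\tau)$.
\end{proof}

\section{Conclusions}\label{sec:conclusions}

Graph isomorphism can be decided in time $n^{O(\log n)}$. We have made no attempt to reduce the constant in the exponent, which is large.

The next goal is $n^{o(\log n)}$. Our recursion loses a factor $n^{O(1)}$ each time it halves a window, and it enumerates primitive groups of order up to $b^{O(\log b)}$. Both losses would have to be avoided. A natural test case is the gap problem of~\cite{OWWZ14} on dense graphs, for which a polynomial-time algorithm is asked for in~\cite{DGNN26}. It would also be interesting to compute canonical forms within our time bound.

\end{document}
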